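# Counting within a Factor $|F|^{\epsilon}$: the Distance Approach on a Tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the logarithm of the cardinality of an arbitrary subset $F$ of the Boolean cube is determined within a factor of $1\pm\epsilon$ by the value of one random optimization problem of polynomial size. The problem is to place points of $F$ at the leaves of a tree so that they have large random weights and small mutual Hamming distances. If $F$ is closed under unions and intersections, this is a minimum cut problem. We obtain a randomized polynomial time approximation scheme for the logarithm of the number of antichains, stable matchings, minimum $s$–$t$ cuts and bipartite independent sets, however small that logarithm is. We prove that for general $F$ linear optimization alone gives no constant factor. Finally, we approximate the logarithm of the permanent of a 0-1 matrix within a constant factor in deterministic polynomial time.

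## 1. Introduction

Let $F$ be a family of subsets of $\{1,\dots,n\}$. Replacing each subset by its vector of signs, we regard $F$ as a subset of the cube $C_n=\{-1,1\}^n$. The paper [Barvinok and Samorodnitsky 01] asks what can be learned about $|F|$ in polynomial time from the following oracle.

**(1.1) Optimization Oracle for $F\subset C_n$**

**Input:** A vector $\gamma\in\mathbb Z^n$.

**Output:** The number $\max_{x\in F}\langle\gamma,x\rangle$.

That paper estimates $|F|$ from the average Hamming distance between a random point and $F$. It pays particular attention to *small* families, about which an estimate within a factor of $c^n$ says nothing. If $\ln|F|=n^{\alpha}$, it places $\ln|F|$ between $n^{2\alpha-1}$ and $n^{(1+\alpha)/2}$, up to logarithmic factors. Better random weights were found in [Barvinok and Samorodnitsky 07], but a gap of this shape remained. The natural question is whether random optimization can determine $\ln|F|$ within a constant factor, or even within $1+\epsilon$.

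The principal examples of those papers now have fully polynomial randomized approximation schemes. These include perfect matchings [Jerrum et al. 04], [OpenAI 26], bases of a matroid [Anari et al. 19] and common bases of two matroids [Chen and Liu 26]. One classical source of optimization oracles, the minimum cut, has resisted.

**(1.2) Example: Lattice families.** We call $F$ a *lattice family* if it is closed under coordinatewise maximum $\vee$ and minimum $\wedge$. Each of the following is described by a lattice family whose oracle is a minimum cut computation:

- the ideals of a poset, which are in bijection with its antichains;
- the independent sets of a bipartite graph, after complementing one side;
- the minimum $s$–$t$ cuts of a network;
- the stable matchings of a marriage instance, encoded by sets of rotations.

Approximate counting in these families belongs to the class of #BIS, the problem of counting bipartite independent sets [Dyer et al. 04], [Chebolu et al. 12]. No fully polynomial scheme is known for it. The fastest general algorithm that we know of takes time $\exp\{\widetilde O(n^{1/3})\}$ [Liu and Yin 26]. In polynomial time, [Narang 26] obtains a factor of $(1+\epsilon)^n$ for the hard-core model on bipartite graphs of degree at most $\Delta$ at fugacity at least $\epsilon^{-\Delta}$. A one-step bound by random weights was studied for such models in [Shpakova and Bach 16].

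Our main idea is as follows. A single optimization with random weights misjudges rigid blocks. If $s$ coordinates always change together, they collect a weight of order $\sqrt s$ but contribute only $\ln 2$ to $\ln|F|$. We therefore optimize over many points of $F$ at once. The points sit at the leaves of a tree, nearby leaves receive similar weights, and we charge for the Hamming distance between the points. With the right charges, blocks of all sizes are valued correctly at the same time. Moreover, a tree of constant branching and logarithmic depth suffices.

The paper is organized as follows.

In Section 2, we define the Tree Problem and state the main result: for **every** $F$, its value is $(1\pm\epsilon)\ln|F|\pm\epsilon$. For weighted sums, the error is $\epsilon$ times the entropy, plus $\epsilon$.

In Section 3, we solve the Tree Problem in polynomial time for lattice families with log-supermodular weights. This estimates $|F|$ within a factor of $|F|^{\epsilon}$ in all the cases of Example 1.2.

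In Section 4, we show that the gap in [Barvinok and Samorodnitsky 01] cannot be closed, beyond logarithmic factors, by any polynomial algorithm that uses only Oracle 1.1.

In Section 5, we return to permanents and obtain a constant factor for the logarithm without using randomness.

In Section 6, we prove the main result.

In Section 7, we discuss what remains open. In particular, we do not obtain a fully polynomial scheme for #BIS.

## 2. The Tree Problem

**(2.1) Definitions.** The Hamming distance in $C_n$ is $\operatorname{dist}(x,y)=(n-\langle x,y\rangle)/2$. Let $F\subset C_n$ be non-empty and let $f:F\to\mathbb R$ be a function. We put
$$Z=\sum_{x\in F}e^{f(x)},\qquad \mu(x)=\frac{e^{f(x)}}{Z},\qquad H=-\sum_{x\in F}\mu(x)\ln\mu(x).$$
For $f=0$ we have $\ln Z=H=\ln|F|$.

Fix integers $N\ge2$ and $k\ge1$ and a number $\delta>0$. Let
$$\delta_j=\delta\,(1+1/N)^{j-1},\qquad t_j=\delta_1+\dots+\delta_j,\qquad t_0=0,\qquad T=t_k .$$
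Consider the rooted tree in which every vertex of depth less than $k$ has $N$ children. It has $N^k$ leaves.

Attach independent standard Gaussian vectors $g_w\in\mathbb R^n$ to the vertices other than the root. If $w$ has depth $j$ and parent $v$, let
$$\xi_w=\sqrt{\delta_j}\Bigl(g_w-\frac1N\sum_{w'\text{ child of }v}g_{w'}\Bigr).$$
The *weight* $\gamma_\omega$ of a leaf $\omega$ is the sum of the vectors $\xi_w$ along the path from the root to $\omega$.

A *labeling* $\mathbf x$ assigns a point $x_\omega\in F$ to every leaf. For a vertex $v$, let $\bar x_v$ be the average of the labels below $v$. Let $D_v(\mathbf x)$ be the average of $\operatorname{dist}(x_\omega,x_{\omega'})$ over all ordered pairs of leaves below $v$, equal leaves included. Thus
$$D_v(\mathbf x)=\frac{n-\|\bar x_v\|^2}{2}.\tag{2.1.1}$$

**(2.2) The Tree Problem.** Find the maximum $\Gamma$, over all labelings, of
$$J(\mathbf x)=\frac1{N^k}\sum_{\omega}\bigl(f(x_\omega)+\langle\gamma_\omega,x_\omega\rangle\bigr)-\sum_{j=1}^k\frac{\delta_j}{N^{j-1}}\sum_{v\text{ of depth }j-1}D_v(\mathbf x).$$

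For example, suppose that $F$ is a single point and $f=0$. The weights $\gamma_\omega$ sum to zero, so $\Gamma=0=\ln|F|$.

**(2.3) Theorem.** *For every non-empty $F\subset C_n$ and every $f$ we have*
$$\mathbf E\,e^{N\Gamma}\le Z^N,\tag{2.3.1}$$
$$\mathbf E\,\Gamma\ge\ln Z-\frac{3H}{N}-\frac{\delta n}{2}-4ne^{-T/2},\tag{2.3.2}$$
$$\operatorname{Var}\Gamma\le2\delta n.\tag{2.3.3}$$

The proof is given in Section 6.

**(2.4) Corollary.** *Let $0<\epsilon\le1/2$. Choose $N=\lceil3/\epsilon\rceil$, $\delta=\epsilon^2/(200n)$ and the smallest $k$ for which $T\ge2\ln(16n/\epsilon)$. Then the tree has $(n/\epsilon)^{O(\epsilon^{-1}\ln\epsilon^{-1})}$ leaves, and with probability at least $0.91$,*
$$\ln Z-\epsilon H-0.6\,\epsilon\le\Gamma\le\ln Z+0.6\,\epsilon .$$

*Proof.* The numbers $\delta_j$ grow geometrically, so $k=O(N\ln(n/\epsilon))$. This gives the bound on $N^k$.

By (2.3.1) and Jensen's inequality, $\mathbf E\,\Gamma\le\ln Z$. By (2.3.2), $\mathbf E\,\Gamma\ge\ln Z-\epsilon H-\epsilon/400-\epsilon/4$. By (2.3.3) and Chebyshev's inequality, $|\Gamma-\mathbf E\,\Gamma|\le\epsilon/3$ with probability at least $0.91$. $\square$

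**(2.5) The idea of the proof and its sources.** An exact formula for $\ln Z$ by $n$ alternations of expectation and maximization appears in [Hazan and Jaakkola 12]. A continuous analogue is the control formula of [Boué and Dupuis 98]. Replacing expectations by averages over a tree of samples is standard in stochastic programming [Shapiro and Nemirovski 05].

The difficulty is that an optimizer exploits a finite sample. The usual remedy is a union bound, which makes the branching grow with $n$ and the tree superpolynomial. Inequality (2.3.1) shows that nothing is gained by this exploitation, even for $N=2$. The reason is an exact cancellation. Centering removes one Gaussian vector from each group of siblings. Linearizing the distance penalty by a Gaussian integral (the Hubbard–Stratonovich transformation) puts exactly that vector back.

For (2.3.2), we construct a labeling by stochastic localization [Eldan 13], in the form described in [El Alaoui and Montanari 22]. Its expected penalty is a Riemann sum for the entropy. Because the steps grow geometrically, the error of this sum is proportional to $H$ rather than to $n$.

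## 3. Application: Counting in Lattice Families

A function $f$ on a lattice family is *supermodular* if $f(x\vee y)+f(x\wedge y)\ge f(x)+f(y)$. We assume that $f$ has rational values, supplied by an oracle. We first recall how a lattice family is recovered from Oracle 1.1.

**(3.1) Lemma.** *A non-empty lattice family $F$ is the set of points of $C_n$ satisfying all constraints of the forms $x_i=1$, $x_i=-1$ and $x_i\le x_j$ that are valid on $F$. These constraints can be found by $O(n^2)$ calls of Oracle 1.1.*

*Proof.* The validity of each constraint is decided by one call.

Suppose that $z$ satisfies all valid constraints, and let $a^0$ be the smallest point of $F$. A coordinate equal to $1$ in $a^0$ is equal to $1$ on all of $F$, so $a^0\le z$.

If $z_i=1$, then $F$ has a smallest point $a^i$ whose $i$-th coordinate is $1$. If $a^i_j=1$, then $x_i\le x_j$ on $F$, and hence $z_j=1$. Thus $a^i\le z$. It follows that $z$ is the coordinatewise maximum of $a^0$ and the points $a^i$, so $z\in F$. $\square$

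**(3.2) Algorithm for estimating $\ln Z$**

**Input:** A lattice family $F$ given by Oracle 1.1, a supermodular function $f$, and a rational $0<\epsilon\le1/2$.

**Output:** A number $\alpha$ approximating $\ln Z$.

**Algorithm:** Find the constraints of Lemma 3.1. Choose $N,\delta,k$ as in Corollary 2.4. Sample rational approximations to the weights $\gamma_\omega$, so that with probability at least $0.99$ each is within $0.4\,\epsilon$ of the exact weight in the $\ell^1$ norm. Solve Problem 2.2 with these weights and output its value $\alpha$.

**(3.3) Theorem.** *For every fixed $\epsilon$, Algorithm 3.2 runs in polynomial time. With probability at least $0.9$,*
$$\ln Z-\epsilon H-\epsilon\le\alpha\le\ln Z+\epsilon .$$
*If $f(x)=\sum_i h_ix_i+\sum_{i<j}a_{ij}x_ix_j$ with all $a_{ij}\ge0$, then Problem 2.2 is a single minimum cut problem.*

*Proof.* Rounding the weights changes $J$ by at most $0.4\,\epsilon$ on every labeling. Hence the estimate follows from Corollary 2.4.

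The labelings form a lattice family in a cube of dimension $nN^k$, described by explicit constraints. The function $(x,y)\mapsto-\operatorname{dist}(x,y)$ is supermodular. Therefore $J$ is a non-negative combination of supermodular functions. A supermodular function on an explicitly described lattice family can be maximized in polynomial time; see Section 10.3 of [Grötschel et al. 88].

In the quadratic case, take a network with a source, a sink and a vertex $(\omega,i)$ for every leaf and coordinate. Linear terms become arcs at the source or the sink. The distances and the terms $a_{ij}x_ix_j$ become undirected edges of non-negative capacity. The constraints become arcs of infinite capacity. Then $-J$ is the capacity of the corresponding cut, up to an additive constant. $\square$

**(3.4) Corollary.** *For every fixed $\epsilon>0$ there is a randomized polynomial time algorithm which, given a non-empty lattice family $F$ by Oracle 1.1, outputs a number $M$ such that*
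$$|F|^{1-\epsilon}\le M\le|F|^{1+\epsilon}$$
*with probability at least $0.9$. In particular, this holds for all the families of Example 1.2.*

*Proof.* The case $|F|=1$ is recognized from Lemma 3.1. Otherwise $\ln|F|\ge\ln2$, and we apply Theorem 3.3 with $f=0$ and with $\epsilon/3$ in place of $\epsilon$. The error is at most $(\epsilon/3)(\ln|F|+1)\le0.82\,\epsilon\ln|F|$. We output a sufficiently close rational approximation to $e^{\alpha}$. $\square$

Since $H\le n\ln2$, Theorem 3.3 also gives a factor of $(1+\epsilon)^n$ for every log-supermodular partition function. Examples are the hard-core model on any bipartite graph at any fugacities, and the ferromagnetic Ising model with fields of mixed signs. Another is the random cluster model with $q\ge1$, where $n$ is the number of edges. When the entropy is small, the theorem gives correspondingly more.

## 4. Linear Optimization Alone Does Not Suffice

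Theorem 2.3 holds for all families, so one may ask whether Corollary 3.4 does. It does not.

**(4.1) Theorem.** *Let $n$ be sufficiently large and let $3\ln n\le r\le n/200$. No randomized algorithm making at most $e^{r/4}/10$ calls of Oracle 1.1 distinguishes, with probability at least $2/3$, the families with $\ln|F|\le2r$ from those with $\ln|F|\ge\sqrt{rn}/5$.*

For $r=n^{\alpha}$, this is the gap described in Section 1. For $r=O(\ln n)$, it shows that polynomially many calls cannot approximate $\ln|F|$ within a factor of $o(\sqrt{n/\ln n})$.

*Proof.* We hide a random face of the cube behind a net in the sense of [Haussler and Welzl 87].

Open halfspaces cut at most $2^{n^2+1}$ different subsets out of $C_n$ [Muroga 71]. Choose $\lceil2n^2e^{r}\rceil$ independent uniform points. They miss a given set of uniform measure at least $e^{-r}$ with probability at most $e^{-2n^2}$. Hence there is a set $F_0$ with $\ln|F_0|\le2r$ such that, for every $\gamma$, the set
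$$U_\gamma=\Bigl\{x\in C_n:\ \langle\gamma,x\rangle>\max_{y\in F_0}\langle\gamma,y\rangle\Bigr\}$$
has measure less than $e^{-r}$.

Let $\theta=\sqrt{r/2n}$. Define a random face $K$ as follows. Independently, each coordinate is left free with probability $\theta$, and is otherwise fixed at a uniformly random sign. With probability $1-o(1)$, the face has dimension at least $\theta n/2$. In that case $F_1=F_0\cup K$ satisfies $\ln|F_1|\ge\sqrt{rn}/5$.

Fix $\gamma$ and choose signs $s_i$ with $s_i\gamma_i\ge0$. The maximum of $\langle\gamma,\cdot\rangle$ on $K$ is attained at the point $z\in K$ whose free coordinates are $s_i$. With respect to the uniform measure, $z$ has density $\prod_i(1+\theta s_ix_i)$. The second moment of this density is $(1+\theta^2)^n\le e^{r/2}$. By the Cauchy–Schwarz inequality,
$$\mathbf P\{z\in U_\gamma\}\le\bigl(e^{-r}e^{r/2}\bigr)^{1/2}=e^{-r/4}.$$
Unless $z\in U_\gamma$, the oracles for $F_0$ and $F_1$ give the same answer to $\gamma$.

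Now fix the random bits of the algorithm and consider the calls it makes on $F_0$. With probability at least $0.9$ over $K$, all of them are answered identically for $F_1$. Thus the probabilities of any given output on $F_0$ and on $F_1$ differ by at most $0.1$. A successful algorithm would need a difference of at least $1/3-o(1)$. $\square$

## 5. Small Permanents without Randomness

Let $A$ be an $n\times n$ matrix of 0's and 1's with $\operatorname{per}A\ge1$, and let $G$ be its bipartite graph. Deterministic polynomial algorithms now approximate $\operatorname{per}A$ within $(1+\epsilon)^n$ [Dong and Jain 26] and within $e^{o(n)}$ [Kudria et al. 26]. These guarantees are void when, say, $\operatorname{per}A=2^{n^{0.9}}$. We give an estimate that is meaningful at every size. The argument is independent of the previous sections.

**(5.1) Definitions.** Let $P$ be the polytope of doubly stochastic matrices $X=(x_e)$ supported on the edges of $G$. For a probability vector $p$, let
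$$S(p)=\sum_j\bigl(-p_j\ln p_j+(1-p_j)\ln(1-p_j)\bigr).$$
The *Bethe entropy* $\beta(X)$ is the sum of $S$ over the rows of $X$, or equivalently over its columns. Let $b=\max_P\beta$.

We use two known facts. First, $\beta$ is concave on $P$ [Vontobel 13], and $b$ can be computed within any fixed additive error in deterministic polynomial time; see [Anari and Rezaei 19]. Second,
$$b\le\ln\operatorname{per}A,\tag{5.1.1}$$
as deduced in [Gurvits 11] from an inequality of Schrijver.

The Bethe entropy vanishes on a disjoint union of cycles, so we add a term that detects cycles. Let
$$\eta(X)=\min_{\Phi}\sum_{e\notin\Phi}\min\{x_e,1-x_e\},\qquad h=\max_P\eta,$$
where $\Phi$ ranges over the forests of $G$. The number $h$ is the value of a linear program whose constraints are separated by finding a forest of maximum weight. Hence $h$ is computable in polynomial time [Grötschel et al. 88].

Finally, let $\nu$ be the largest number of vertex-disjoint cycles that are alternating with respect to one perfect matching. Such cycles can be switched independently, so $2^\nu\le\operatorname{per}A$.

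**(5.2) Theorem.** *We have*
$$\ln\operatorname{per}A\le28b+2h\le64.5\,\ln\operatorname{per}A .$$
*Consequently, $\ln\operatorname{per}A$ can be approximated within a factor of $65$ in deterministic polynomial time.*

We need three elementary inequalities.

**(5.3) Lemma.** *Let $p_1\ge p_2\ge\dots$ be a probability vector and let $s=1-p_1$. Put*
$$R(p)=\sum_{j\ge2}p_j\ln\frac{s}{p_j},\qquad L(p)=\sum_{j\ge3}p_j,\qquad W(p)=\sum_{j\ne l}p_jp_l\ln\frac{1-p_l}{p_j}.$$
*Then $L\le R$, $\;W\le2R$ and $R\le7S$.*

*Proof.* We may assume $s>0$. Let $q_j=p_j/s$ for $j\ge2$, and let $\sigma$ be the entropy of $q$, so that $R=s\sigma$. Since $1-q^{m-1}\le(m-1)\ln(1/q)$,
$$1-\sum_jq_j^m\le(m-1)\sigma\qquad\text{for }m\ge2.\tag{5.3.1}$$

We have $\sigma\ge\ln(1/q_2)\ge1-q_2$, which gives $L\le R$.

In $W$, the terms with $l=1$ sum to $p_1R$. By $\ln u\le u-1$ and (5.3.1), the terms with $j=1$ sum to at most $\sum_{l\ge2}p_l(s-p_l)\le s^2\sigma=sR$. The remaining terms sum to at most
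$$s^2\sum_jq_j(1-q_j)\Bigl(\ln\frac1s+\ln\frac1{q_j}\Bigr)\le s^2\sigma\Bigl(\ln\frac1s+1\Bigr)\le R .$$
Hence $W\le2R$.

Let $\varphi(t)=-(1-t)\ln(1-t)=t-\sum_{m\ge2}t^m/(m(m-1))$. By (5.3.1),
$$R-S=\sum_{j\ge2}\varphi(p_j)-\varphi(s)\le\sigma\sum_{m\ge2}\frac{s^m}{m}=R\Bigl(\frac1s\ln\frac1{1-s}-1\Bigr).$$
For $s\le3/4$, the last factor is less than $0.85$, so $S\ge R/7$.

For $s>3/4$, the entropy $\tau$ of $p$ exceeds $\ln4$. Since $\varphi(t)\le t$ and $\tau\ge R$, we get $S\ge\tau-1\ge\tau/4\ge R/4$. $\square$

The main step is a coding argument along alternating cycles.

**(5.4) Lemma.** *We have $\ln\operatorname{per}A\le28b+\nu$.*

*Proof.* Let $M$ and $M'$ be independent uniformly random perfect matchings, viewed as maps from rows to columns. Let $Q=(q_{ij})\in P$ be their common matrix of marginals.

Fix $M'$, and define a random walk on the rows. From row $i$, choose a column $j\ne M'(i)$ with probability $q_{ij}/(1-q_{iM'(i)})$, and move to the row matched with $j$ in $M'$. The walk stops if $q_{iM'(i)}=1$.

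The $M'$-alternating cycles are the simple directed cycles of this walk. For such a cycle $c$, let $e^{-\ell(c)}$ be the product of its transition probabilities. We claim that
$$\sum_ce^{-2\ell(c)}\le\nu.\tag{5.4.1}$$

Take a cycle $c_1$ with the smallest $\ell$. Any other cycle meeting $c_1$ leaves some row $i$ of $c_1$ by a different transition. Let $\pi_i$ be the probability of the transition that $c_1$ takes at $i$. The events that the walk from $i$ begins by traversing different simple cycles are disjoint. Hence the cycles that leave $c_1$ at $i$ satisfy $\sum e^{-\ell(c)}\le1-\pi_i\le\ln(1/\pi_i)$.

Summing over $i$, the cycles meeting $c_1$, including $c_1$ itself, satisfy $\sum e^{-\ell(c)}\le1+\ell(c_1)$. By the minimality of $\ell(c_1)$, they contribute at most $e^{-\ell(c_1)}(1+\ell(c_1))\le1$ to the sum in (5.4.1). Discard them and repeat. The successive cycles $c_1,c_2,\dots$ are disjoint, so there are at most $\nu$ rounds. This proves (5.4.1).

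A perfect matching $M$ is determined by the cycles of $M\triangle M'$. Let $\lambda(M)$ be the product of $e^{-2\ell(c)}$ over these cycles. By (5.4.1),
$$\sum_M\lambda(M)\le\prod_c\bigl(1+e^{-2\ell(c)}\bigr)\le e^{\nu}.$$
By Jensen's inequality, $\mathbf E_M\ln\lambda(M)\le\ln(e^\nu/\operatorname{per}A)$. That is,
$$\ln\operatorname{per}A\le\nu+2\,\mathbf E_M\sum_{i:\,M(i)\ne M'(i)}\ln\frac{1-q_{iM'(i)}}{q_{iM(i)}} .$$
Now average over $M'$. By independence, the expected sum becomes the sum of $W$ over the rows of $Q$. By Lemma 5.3, this is at most $14\beta(Q)\le14b$. $\square$

*Proof of Theorem 5.2.* Take a perfect matching with $\nu$ disjoint alternating cycles, and replace its entries along these cycles by $1/2$ on every cycle edge. This gives a point of $P$. Every forest misses an edge of each cycle, so $h\ge\nu/2$. The first inequality now follows from Lemma 5.4.

For the second, let $X\in P$. At every vertex, mark the two edges with the largest $x_e$, or the only edge if there is just one. Let $G'$ consist of the edges marked at both ends. It is a disjoint union of paths and, say, $m$ cycles.

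By Lemma 5.3, the sum of $L$ over the rows is at most $7b$, and so is the sum over the columns. Hence the edges outside $G'$ have total mass at most $14b$. Deleting one edge from each cycle of $G'$ leaves a forest, so $\eta(X)\le14b+m/2$.

By Birkhoff's theorem, $X$ is the expectation of a random perfect matching. A cycle of $G'$ is alternating for this matching unless one of its rows uses an edge that it has not marked. The expected number of such rows is at most $7b$, so $\nu\ge m-7b$. Thus $2h\le35b+\nu$, and by (5.1.1),
$$28b+2h\le63b+\nu\le\Bigl(63+\frac1{\ln2}\Bigr)\ln\operatorname{per}A\le64.5\,\ln\operatorname{per}A .$$

If $h=0$, then $\nu=0$ and $\operatorname{per}A=1$. Otherwise $\operatorname{per}A\ge2$, and it suffices to compute $b$ from above within $0.01$. $\square$

## 6. Proof of Theorem 2.3

*Proof of (2.3.1).* For $y\in\mathbb R^n$, let $Z(y)=\sum_{x\in F}e^{f(x)+\langle y,x\rangle}$. Since $\|x\|^2=n$ on the cube, a standard Gaussian vector $g$ satisfies
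$$\mathbf E\,Z(y+\sqrt t\,g)=e^{tn/2}Z(y).\tag{6.0.1}$$

Let $v$ be a vertex of depth $j$. Let $J_v(\mathbf x;y)$ be the objective of Problem 2.2 for the subtree rooted at $v$, with steps $\delta_{j+1},\dots,\delta_k$ and with $f$ replaced by $f+\langle y,\cdot\rangle$. Let $\Gamma_v(y)$ be its maximum. The random function $\Gamma_v$ depends only on the vectors $g_w$ with $w$ strictly below $v$.

We prove by induction from the leaves that
$$\mathbf E\,e^{\Gamma_v(y)}\le Z(y)\qquad\text{for all }y.\tag{6.0.2}$$
For a leaf, this says that the largest term of $Z(y)$ does not exceed the sum.

Suppose that $v$ has children $w_1,\dots,w_N$, and write $t=\delta_{j+1}$. By (2.1.1),
$$NJ_v(\mathbf x;y)=\sum_{l=1}^NJ_{w_l}(\mathbf x;y+\xi_{w_l})+\frac{Nt}{2}\|\bar x_v\|^2-\frac{Ntn}{2}.$$
Let $u$ be a new independent Gaussian vector with mean $0$ and covariance $(t/N)I$. Then
$$\exp\Bigl\{\frac{Nt}{2}\|\bar x_v\|^2\Bigr\}=\mathbf E_u\exp\{N\langle u,\bar x_v\rangle\}=\mathbf E_u\exp\Bigl\{\sum_l\langle u,\bar x_{w_l}\rangle\Bigr\}.$$
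Adding $\langle u,\bar x_{w_l}\rangle$ to $J_{w_l}$ is the same as adding $u$ to its second argument. Therefore, for every labeling,
$$e^{NJ_v(\mathbf x;y)}=e^{-Ntn/2}\,\mathbf E_u\prod_le^{J_{w_l}(\mathbf x;\,y+\xi_{w_l}+u)}\le e^{-Ntn/2}\,\mathbf E_u\prod_le^{\Gamma_{w_l}(y+\xi_{w_l}+u)}.$$
The right-hand side does not depend on $\mathbf x$, so it bounds $e^{N\Gamma_v(y)}$.

The covariance of $\xi_{w_l}$ and $\xi_{w_m}$ is $(t-t/N)I$ for $l=m$ and $-(t/N)I$ for $l\neq m$. Hence the vectors $\xi_{w_l}+u$ are *independent* Gaussian vectors with covariance $tI$. They are also independent of the functions $\Gamma_{w_l}$, which are independent of each other. Taking expectations and using the induction hypothesis and (6.0.1), we get
$$\mathbf E\,e^{N\Gamma_v(y)}\le\bigl(e^{-tn/2}\,\mathbf E\,Z(y+\sqrt t\,g)\bigr)^N=Z(y)^N .$$
Jensen's inequality now gives (6.0.2) for $v$. At the root, with $y=0$, the last display is (2.3.1). $\square$

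For the lower bound we use two standard facts about Gaussian observations.

**(6.1) Definitions and facts.** Let $X$ have distribution $\mu$, let $V_t$ be an independent standard Brownian motion in $\mathbb R^n$, and let $Y_t=tX+V_t$.

Given $(Y_s)_{s\le t}$, the conditional distribution of $X$ is proportional to $\mu(x)e^{\langle Y_t,x\rangle}$, so it depends only on $Y_t$. Let $a_t$ be its mean, and let
$$d(t)=\tfrac12\,\mathbf E\|X-a_t\|^2 .$$
Equivalently, $d(t)$ is the expected Hamming distance between two independent samples from this conditional distribution. The function $d$ is non-increasing, and $d(0)\le n/2$. Estimating each $X_i$ by the sign of the $i$-th coordinate of $Y_t$ gives $d(t)\le ne^{-t/2}$.

The first fact is the innovation theorem [Liptser and Shiryaev 01, Chapter 7]: the process
$$B_t=Y_t-\int_0^ta_s\,ds$$
is a standard Brownian motion with respect to the filtration of $Y$.

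The second is the relation between information and mean square error [Guo et al. 05], which here reads
$$H=\int_0^\infty d(t)\,dt.\tag{6.1.1}$$

Since $B_T=V_T+\int_0^T(X-a_s)\,ds$ and $V$ is independent of $X$, we also have
$$\mathbf E\langle B_T,X\rangle=\int_0^T\mathbf E\langle X-a_s,X\rangle\,ds=2\int_0^Td(s)\,ds.\tag{6.1.2}$$

*Proof of (2.3.2).* We construct the vectors $g_w$ together with a random labeling.

Give the root the state $y=0$. Suppose that a vertex $v$ of depth $j-1$ has state $y_v$. For each child $w$, independently, sample the pair $(y_w,\sqrt{\delta_j}\,g_w)$ from the conditional distribution of
$$(Y_{t_j},\ B_{t_j}-B_{t_{j-1}})\qquad\text{given}\qquad Y_{t_{j-1}}=y_v .$$
At each leaf $\omega$, independently, sample $x_\omega$ from the conditional distribution of $X$ given $Y_T=y_\omega$.

By the innovation theorem, the vectors $g_w$ of depth $j$ are independent standard Gaussian vectors, conditionally on everything sampled at smaller depths. So all the $g_w$ have the joint distribution required in Section 2, and $\mathbf E\,\Gamma\ge\mathbf E\,J(\mathbf x)$.

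By the Markov property, along each path from the root to a leaf the states, the increments and the label have the same joint distribution as the $Y_{t_j}$, the increments of $B$, and $X$. We now estimate the three parts of $J$.

First, $\mathbf E f(x_\omega)=\mathbf E f(X)=\ln Z-H$.

Second, let $w$ lie on the path to $\omega$, and let $w'\ne w$ be its sibling. Given the state of their parent, $g_{w'}$ has mean zero and is independent of $x_\omega$. So centering multiplies the expected gain by $1-1/N$. By (6.1.1) and (6.1.2),
$$\mathbf E\langle\gamma_\omega,x_\omega\rangle=\Bigl(1-\frac1N\Bigr)\mathbf E\langle B_T,X\rangle\ge2\Bigl(1-\frac1N\Bigr)H-4ne^{-T/2}.$$

Third, consider two distinct leaves whose last common ancestor has depth $i$. Their labels are conditionally independent given the state of that ancestor, so their expected distance is $d(t_i)$. Since $d$ is non-increasing, $\mathbf E\,D_v\le d(t_{j-1})$ for $v$ of depth $j-1$. For $j\ge2$,
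$$\delta_j\,d(t_{j-1})=\Bigl(1+\frac1N\Bigr)\delta_{j-1}\,d(t_{j-1})\le\Bigl(1+\frac1N\Bigr)\int_{t_{j-2}}^{t_{j-1}}d(t)\,dt .$$
Hence the expected penalty is at most $\delta n/2+(1+1/N)H$.

Adding the three estimates gives (2.3.2). $\square$

*Proof of (2.3.3).* For a fixed labeling, $J$ is an affine function of the vectors $g_w$. If $w$ has depth $j$ and parent $v$, the coefficient of $g_w$ is $\sqrt{\delta_j}\,N^{-j}(\bar x_w-\bar x_v)$. The sum of $\|\bar x_w-\bar x_v\|^2$ over the children of $v$ is at most $Nn$. So the squared norm of the gradient of $J$ is at most
$$n\sum_{j\ge1}\frac{\delta_j}{N^j}\le\frac{\delta nN}{N^2-N-1}\le2\delta n .$$
A maximum of such functions is Lipschitz with constant $\sqrt{2\delta n}$. The Gaussian Poincaré inequality completes the proof. $\square$

## 7. Concluding Remarks

*Dependence on $\epsilon$.* The exponent in the running time of Algorithm 3.2 grows like $\epsilon^{-1}\ln\epsilon^{-1}$. A running time polynomial in both $n$ and $1/\epsilon$ would give a fully polynomial scheme for #BIS, by taking $\epsilon$ of order $1/n$ times the desired relative error. We have not achieved this.

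*Certificates for arbitrary families.* By (2.3.1) and Markov's inequality, with probability at least $1-e^{-Nr}$ every labeling satisfies $J(\mathbf x)\le\ln Z+r$. Thus any heuristic for the Tree Problem gives a valid lower bound for the count, for any family $F$. The bound is nearly sharp if the heuristic is nearly optimal. In the other direction, the relaxation of Problem 2.2 with $f=0$ to the convex hull of $F$, with $\ell^1$ distances, is a linear program that can be solved using Oracle 1.1. It is exact for lattice families, and by Theorem 4.1 it can be far from exact in general. It would be interesting to know its gap for other natural families.

*Permanents.* We made no attempt to optimize the constant in Theorem 5.2. We do not know whether it can be replaced by $1+\epsilon$, or whether a similar deterministic estimate holds for perfect matchings in non-bipartite graphs.

## References

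[Anari et al. 19] N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant, Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid, *Proc. STOC 2019*.

[Anari and Rezaei 19] N. Anari and A. Rezaei, A tight analysis of Bethe approximation for permanent, *Proc. FOCS 2019*.

[Barvinok and Samorodnitsky 01] A. Barvinok and A. Samorodnitsky, The distance approach to approximate combinatorial counting, *Geom. Funct. Anal.* **11** (2001); arXiv:math/0005263.

[Barvinok and Samorodnitsky 07] A. Barvinok and A. Samorodnitsky, Random weighting, asymptotic counting, and inverse isoperimetry, *Israel J. Math.* **158** (2007), 159–191.

[Boué and Dupuis 98] M. Boué and P. Dupuis, A variational representation for certain functionals of Brownian motion, *Ann. Probab.* **26** (1998).

[Chebolu et al. 12] P. Chebolu, L. A. Goldberg and R. Martin, The complexity of approximately counting stable matchings, *Theoret. Comput. Sci.* **437** (2012).

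[Chen and Liu 26] X. Chen and K. Liu, An FPRAS for counting common bases of two matroids, arXiv:2610.06724.

[Dong and Jain 26] D. Dong and V. Jain, A deterministic $(1+\varepsilon)^n$ approximation for the permanent of a nonnegative matrix, arXiv:2609.11049.

[Dyer et al. 04] M. Dyer, L. A. Goldberg, C. Greenhill and M. Jerrum, The relative complexity of approximate counting problems, *Algorithmica* **38** (2004).

[El Alaoui and Montanari 22] A. El Alaoui and A. Montanari, An information-theoretic view of stochastic localization, *IEEE Trans. Inform. Theory* **68** (2022).

[Eldan 13] R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, *Geom. Funct. Anal.* **23** (2013).

[Grötschel et al. 88] M. Grötschel, L. Lovász and A. Schrijver, *Geometric Algorithms and Combinatorial Optimization*, Springer, 1988.

[Guo et al. 05] D. Guo, S. Shamai and S. Verdú, Mutual information and minimum mean-square error in Gaussian channels, *IEEE Trans. Inform. Theory* **51** (2005).

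[Gurvits 11] L. Gurvits, Unleashing the power of Schrijver's permanental inequality with the help of the Bethe approximation, arXiv:1106.2844.

[Haussler and Welzl 87] D. Haussler and E. Welzl, $\epsilon$-nets and simplex range queries, *Discrete Comput. Geom.* **2** (1987).

[Hazan and Jaakkola 12] T. Hazan and T. Jaakkola, On the partition function and random maximum a-posteriori perturbations, arXiv:1206.6410.

[Jerrum et al. 04] M. Jerrum, A. Sinclair and E. Vigoda, A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries, *J. ACM* **51** (2004), 671–697.

[Kudria et al. 26] S. Kudria, J. Luo and M. Majid, Subexponential approximation of the permanent in deterministic polynomial time, arXiv:2609.10516.

[Liptser and Shiryaev 01] R. S. Liptser and A. N. Shiryaev, *Statistics of Random Processes I*, second edition, Springer, 2001.

[Liu and Yin 26] J. Liu and Y. Yin, Approximating #BIS in $\exp(\widetilde O(n^{1/3}))$ time, arXiv:2611.06657.

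[Muroga 71] S. Muroga, *Threshold Logic and Its Applications*, Wiley, 1971.

[Narang 26] I. Narang, Separations between #BIS and #IS, arXiv:2610.38164.

[OpenAI 26] OpenAI, A fully polynomial randomized approximation scheme for perfect matchings in general graphs, preprint, github.com/openai/math, 2026.

[Shapiro and Nemirovski 05] A. Shapiro and A. Nemirovski, On complexity of stochastic programming problems, in: *Continuous Optimization*, Springer, 2005.

[Shpakova and Bach 16] T. Shpakova and F. Bach, Parameter learning for log-supermodular distributions, arXiv:1608.05258.

[Vontobel 13] P. O. Vontobel, The Bethe permanent of a nonnegative matrix, *IEEE Trans. Inform. Theory* **59** (2013).
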